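\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\Hs}{\dot H^{-\sigma}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\labelenumi}{\normalfont(\roman{enumi})}

\title[Non-uniqueness in the energy space]{On non-uniqueness of finite-energy mild solutions to the two-dimensional Navier-Stokes equations}
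\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every divergence-free datum in $L^2(\bT^2)$ or $L^2(\bR^2)$ admits infinitely many mild solutions of the unforced Navier-Stokes equations in $C([0,T];L^2)$. The same holds in every dimension at the Lions exponent. On the torus, the regularity of these solutions is optimal up to a constant factor, and we determine exactly which Besov spaces have the unconditional uniqueness property, at and above the Lions exponent. For any dimension and any power of the Laplacian, uniqueness fails for every datum in every periodic Besov space that does not embed into $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, $\alpha>0$ and $A:=(-\Delta)^\alpha$. We study the Cauchy problem
\begin{equation}\label{e:NSE}\tag{NSE${}^\alpha$}
\begin{cases}
\partial_tu+\Div(u\otimes u)+Au+\nabla p=0\\
\Div u=0\\
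u(0)=\uin
\end{cases}
\end{equation}
on $\Omega=\bT^d=\bR^d/\bZ^d$ or $\Omega=\bR^d$. The Navier-Stokes equations are the case $\alpha=1$. Initial data are always divergence-free. With $\bP$ the Leray projection, put
\[
\cE F(t):=\int_0^te^{-(t-\tau)A}F(\tau)\,d\tau,\qquad \cS F:=-\bP\Div\cE F .
\]
A \emph{mild solution} is a solution of $u=e^{-tA}\uin+\cS(u\otimes u)$. If $u\in C([0,T];L^2)$, then $u\otimes u$ is an integrable function and $u$ solves \eqref{e:NSE} in the usual distributional sense. \emph{Unconditional uniqueness} holds in a space $X$ if each datum has at most one mild solution in $C([0,T];X)$.

The energy space $L^2$ is scale-invariant at the \emph{Lions exponent}
\[
\alpha_d:=\frac{d+2}4,\qquad\text{so that }\alpha_2=1 .
\]
For $\alpha=\alpha_d$, it is classical that each $\uin\in L^2$ has exactly one solution in $C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^\alpha)$ \cite{Li}, and that this solution is bounded in every $H^k$ on compact subintervals of $(0,\infty)$. We call it the \emph{Leray solution}.

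For $\alpha=1$, unconditional uniqueness in $L^p$ is due to Fabes, Jones and Rivi\`ere \cite{FJR} when $p>d$, and to Furioli, Lemari\'e-Rieusset and Terraneo \cite{FLT} when $p=d\ge3$; see also \cite{LM}. The remaining critical case $p=d=2$ is listed as open by Lemari\'e-Rieusset \cite{LR} and by Cheskidov and Hou \cite{CH}. Uniqueness is known in the smaller Lorentz space $L^{2,1}(\bT^2)$ \cite{LR}, and in $L^{2,r}(\bT^2)$, $1<r<2$, under an additional smoothing hypothesis \cite{Ra}.

In the other direction, Buckmaster and Vicol \cite{BV} used convex integration to obtain non-uniqueness in $C_tL^2(\bT^3)$. This was extended to $\alpha<\alpha_d$ in \cite{LT,BCV} for $d=3$ and in \cite{LQ} for $d=2$. For the two-dimensional Navier-Stokes equations, Cheskidov and Luo \cite{CL23} reached $C_tL^p$ for all $p<2$. Cheskidov and Hou \cite{CH} showed that uniqueness fails for a dense set of data in each space $B^s_{q,r}(\bT^d)$ with $s<0$, and for all data in a range of critical and subcritical ones. Fujii \cite{Fu1} classified the critical Besov spaces for $d\ge3$, and observed that on the torus his construction also covers $s=0$, $r>2$. In \cite{Fu2} he found, for each $r>1$, an external force that admits two small stationary solutions in $\dot B^0_{2,r}(\bR^2)$.

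This paper settles the case $p=d=2$ in the negative, with no force, and completes the classification of Besov spaces on $\bT^2$.

\subsection{Failure of unconditional uniqueness in the energy space}

Fix a smooth radial function $0\le\chi\le1$, supported in $B(0,1)$ and equal to $1$ on $B(0,9/10)$. Let $P_{\le N}$ be the Fourier multiplier with symbol $\chi(\xi/N)$. Set $P_1:=P_{\le1}$ and $P_N:=P_{\le N}-P_{\le N/2}$ for dyadic $N\ge2$. The norm of $f$ in $B^s_{q,r}$ is the $\ell^r$ norm of $(N^s\|P_Nf\|_{L^q})_N$.

\begin{theorem}[Non-uniqueness in $C_tL^2$]\label{thm:L2}
Let $d\ge2$, $\alpha=\alpha_d$, and $\Omega=\bT^d$ or $\bR^d$. Let $\uin\in L^2(\Omega)$, with Leray solution $v$. For any $0<t_1<t_2$ and $\delta>0$, there are infinitely many mild solutions $u\in C([0,\infty);L^2)$ with datum $\uin$ such that
\begin{enumerate}
\item $u(t)=v(t)$ for $t\notin(t_1,t_2)$, and $\sup_t\|u(t)-v(t)\|_{L^2}<\delta$;
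\item $u-v\in C([0,\infty);B^{d/2}_{1,r})$ for every $r>1$, and
\begin{equation}\label{e:rate}
\limsup_{N\to\infty}\ N^{d/2}\log N\,\sup_t\|P_N(u-v)(t)\|_{L^1}\le C_d,
\end{equation}
where $C_d$ depends only on $d$.
\end{enumerate}
\end{theorem}

Taking $\uin=0$ gives non-zero solutions of the two-dimensional Navier-Stokes equations that are continuous in $L^2$ and compactly supported in time. Since $B^1_{1,r}\hookrightarrow L^{2,r}$ for $d=2$, the uniqueness theorem in $L^{2,1}$ does not extend to any $L^{2,r}$ with $r>1$.

\begin{remark}
Uniqueness of two-dimensional weak solutions in $C_tL^2$ is sometimes quoted as a known fact, for instance in \cite{CL22,CL23}. As pointed out in \cite{LR}, the proofs of uniqueness in $C_tL^d$ use estimates that fail for $d=2$. Theorem \ref{thm:L2} shows that the statement itself is false for $d=2$. The non-uniqueness constructions in \cite{CL22,CL23} are not affected.
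\end{remark}

By Bernstein's inequality, \eqref{e:rate} gives $\|P_N(u-v)\|_{L^2}\lesssim1/\log N$ for large $N$. Only the constant in this bound can be improved.

\begin{theorem}[Uniqueness]\label{thm:unique}
Let $d\ge2$ and $\alpha=\alpha_d$. There is $c_d>0$ such that a mild solution $u\in C([0,T];L^2(\bT^d))$ is the Leray solution in each of the following cases:
\begin{enumerate}
\item $u\in C([0,T];B^0_{2,1})$;
\item $\displaystyle\limsup_{N\to\infty}\ \log N\sup_{t_0\le t\le T}\|P_Nu(t)\|_{L^2}<c_d$ for every $t_0\in(0,T)$.
\end{enumerate}
\end{theorem}

Part (i) rests on a standard product estimate, whose stationary counterpart is recalled in \cite{Fu2}.

We now describe the mechanism behind Theorem \ref{thm:L2}. In convex integration schemes such as \cite{DS,BV}, the quadratic term of the perturbation cancels the stress, and the linear term is an error. At $\alpha=\alpha_d$, concentration no longer makes that error small. We instead use the linear term to move the stress to a finer scale without increasing its $L^\infty_tL^1_x$ norm. At each time the stress is a single small \emph{pulse} of mass $a$, which jumps from place to place. The Stokes flow driven by the pulses has $L^2$ norm of order $a$. For a suitable shape of pulse, its mean Reynolds stress is a \emph{positive} multiple of the stress that drives it. Hence each passage to a finer scale lowers the mass that is needed:
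\[
a_{j+1}=a_j-\gamma a_j^2,\qquad\gamma>0 .
\]
Thus $a_j\sim1/(\gamma j)$. The stress tends to zero, and the velocity increments are almost orthogonal and square summable.

Several earlier ideas are related to this. A single moving concentrated block that acts through its time average appears in the work of Bru\`e, Colombo and Kumar \cite{BCK} on the Euler equations. Zhao \cite{Zh} exploits a logarithmic accumulation of energy over scales to construct stationary solutions in $L^2(\bR^3)$. Amplitudes of order $1/j$ and the threshold $r=1$ occur in the linear Oseen problem solved in \cite{Fu2}. Theorem \ref{thm:L2} is also analogous to the non-uniqueness found by Ni and Sacks \cite{NS} and Terraneo \cite{Te} for the doubly critical semilinear heat equation.

\subsection{Singular solutions}

For distributions on $\bT^d$ that are not square integrable, we define the product as in \cite{CH}; see also \cite{LR,ABGN}. Fix $\sigma:=d/2+2\alpha+2$. Let $\Hs$ be the homogeneous Sobolev space of distributions modulo constants, and set
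\[
\Pi(f,g):=\sum_{N,M}\|P_Nf\otimes P_Mg\|_{\Hs}.
\]
If $\Pi(u,u)<\infty$, then $u\otimes u:=\sum_{N,M}P_Nu\otimes P_Mu$ in $\Hs$. For $u\in L^2$ this is the ordinary product modulo constants; see \eqref{e:Pi}. From a mild solution we require that $\Pi(u(t),u(t))<\infty$ for all $t>0$ and that $u\otimes u\in L^1((0,T);\Hs)$.

\begin{theorem}[Singular solutions with arbitrary data]\label{thm:sing}
Let $d\ge2$, $\alpha>0$ and $T>0$. Let $(Y_r)_{r>2}$ be either of the two families $B^0_{\infty,r}(\bT^d)$ and $B^{d/2}_{1,r}(\bT^d)$. Every divergence-free distribution $\uin$ on $\bT^d$ admits infinitely many mild solutions $u$ such that
\[
u-e^{-tA}\uin\in C([0,T];Y_r)\quad\text{for all }r>2 .
\]
\end{theorem}

The proof combines the scheme of \cite{CH} with Fujii's idea \cite{Fu1} of spreading a perturbation over many dyadic shells.

\subsection{Classification of Besov spaces}

Put
\[
s_q:=\max\Big\{\frac dq-\frac d2,\,0\Big\}.
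\]
Recall that $B^s_{q,r}(\bT^d)\hookrightarrow L^2$ if and only if $s>s_q$, or $s=s_q$ and $r\le2$. When $r=\infty$ the semigroup is not strongly continuous. In that case $C([0,T];B^s_{q,\infty})$ denotes the bounded functions that are norm continuous on $(0,T]$ and continuous at $t=0$ in the sense of distributions.

\begin{theorem}[Classification]\label{thm:class}
Let $d\ge2$, $s\in\bR$, $q,r\in[1,\infty]$, $X=B^s_{q,r}(\bT^d)$ and $T>0$.
\begin{enumerate}
\item Let $\alpha>0$. If $X$ does not embed into $L^2$, then every datum in $X$ has infinitely many mild solutions in $C([0,T];X)$.
\item Let $\alpha\ge\alpha_d$. Put $r_*=1$ if $\alpha=\alpha_d$ and $q\le2$, and $r_*=2$ otherwise. Unconditional uniqueness holds in $X$ if and only if
\[
s>s_q,\qquad\text{or}\qquad s=s_q\ \text{ and }\ r\le r_* .
\]
In all other cases, every datum in $X$ has infinitely many mild solutions in $C([0,T];X)$.
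\end{enumerate}
\end{theorem}

Part (i) contains the main non-uniqueness theorem of \cite{CH} in every dimension. Part (ii) gives the full answer for the Navier-Stokes equations on $\bT^2$. For $\alpha<\alpha_d$, and in particular for the Navier-Stokes equations with $d\ge3$, we do not classify the Besov spaces that embed into $L^2$.

\subsection{Notation}

The letters $N$ and $M$ denote dyadic integers. Unless indicated otherwise, implicit constants depend only on $d$ and $\alpha$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$, where $|x|$ is the distance to the origin in $\Omega$. A \emph{stress} is a field of trace-free symmetric matrices, measured in the Frobenius norm. Put
\[
u\odot w:=\tfrac12(u\otimes w+w\otimes u)-\tfrac1d(u\cdot w)I .
\]
Then $|u\odot w|\le|u||w|$, $|u\odot u|\simeq|u|^2$ and $\cS(u\otimes u)=\cS(u\odot u)$.

For functions of $(t,x)$, let $\|\cdot\|_p$ be the norm of $L^\infty((0,1);L^p(\Omega))$, and let
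\[
[f]_p:=\|f\|_p+\sup_{y\ne0}|y|^{-1/2}\|f(\cdot,\cdot+y)-f\|_p\simeq\sup_NN^{1/2}\|P_Nf\|_p .
\]
Note that $[fg]_1\le[f]_2[g]_2$. Let $\omega(x):=\langle x\rangle^{1/2}$; this weight matters only on $\bR^d$. Finally, for $0<\ell\le h\le1$, set
\[
b_N(w):=N^{d/2}\|P_Nw\|_1,\qquad\Gamma_N(h,\ell):=\min\{Nh,\,1,\,(N\ell)^{-1/2}\}.
\]
We refer to \cite{BCD} for Bernstein's inequality and the basic properties of Besov spaces.

\subsection{Organization}

Section \ref{sec:lwp} contains the positive results, including Theorem \ref{thm:unique}. Section \ref{sec:iteration} states two iteration propositions, from which Section \ref{sec:thms} deduces the other theorems. Sections \ref{sec:ci}--\ref{sec:pf-main} prove the first proposition, and Section \ref{sec:pf-sing} proves the second.

\section{Local well-posedness and uniqueness}\label{sec:lwp}

In this section $\Omega=\bT^d$. We use the following subcritical result from \cite[Section 2]{CH}.

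\begin{lemma}\label{lem:sub}
Suppose that $\alpha=\alpha_d$ and $2<p<\infty$, or that $\alpha>\alpha_d$ and $p=2$. A mild solution in $C([0,T];L^p)$ is determined by its datum, and it is smooth on $(0,T)\times\bT^d$.
\end{lemma}

\begin{lemma}[Persistence of regularity]\label{lem:persist}
Let $\alpha=\alpha_d$, $q,r\in[1,2]$ and $\uin\in B^{s_q}_{q,r}$. The Leray solution belongs to $C([0,\infty);B^{s_q}_{q,r})$.
\end{lemma}

\begin{proof}
It suffices to consider a short interval $[0,T]$, on which we run the usual fixed-point argument. For $2\le a\le\infty$, let $\|f\|_{Z_a}$ be the $\ell^r$ norm of $(N^{s_q+2\alpha/a}\|P_Nf\|_{L^a_TL^q})_N$. Then $e^{-tA}\uin\in Z_a$, and its $Z_4$ norm tends to $0$ with $T$. If $f,g$ lie in the unit ball of $Z_4$, Bernstein's inequality gives
\[
\|P_{\le N}f\|_{L^4_TL^\infty}\lesssim N^{(d-\alpha)/2},\qquad\|P_Nf\|_{L^4_TL^2}\lesssim c_NN^{-\alpha/2},
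\]
and likewise for $g$. Here $(c_N)$ denotes any sequence in the unit ball of $\ell^r$. Use the first bound for the low-high interactions. For the high-high interactions, use the second bound and Bernstein's inequality from $L^1$ to $L^q$. This gives
\[
\|P_N(f\otimes g)\|_{L^2_TL^q}\lesssim c_NN^{d/2-s_q-\alpha}.
\]
Since $2\alpha=1+d/2$, Young's inequality in time yields $\|\cS(f\otimes g)\|_{Z_a}\lesssim1$ for $2\le a\le\infty$. So for small $T$ there is a mild solution in $Z_4$, and it lies in $Z_2\cap Z_\infty$. Its dyadic blocks are continuous in time. Hence it belongs to $C([0,T];B^{s_q}_{q,r})\cap L^2_TH^\alpha$, and it is the Leray solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
For $f,g\in L^2$, write $f_i=\|P_{2^i}f\|_{L^2}$ and $g_j=\|P_{2^j}g\|_{L^2}$. The function $P_{2^k}(P_{2^i}f\otimes P_{2^j}g)$ vanishes unless the two largest of $i,j,k$ differ by at most $2$. Its $L^2$ norm is $\lesssim2^{\frac d2\min\{i,j,k\}}f_ig_j$. Therefore
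\begin{equation}\label{e:product}
2^{-kd/2}\|P_{2^k}(f\otimes g)\|_{L^2}\lesssim\sum_{i\le k+4}2^{i-k}f_i\sum_{j\le k+2}2^{j-k}g_j+\sum_{j>k+2}\ \sum_{|i-j|\le2}f_ig_j .
\end{equation}
Let $0<t_0<T/2$. Let $\vartheta(t)$ be smooth, equal to $0$ for $t\le t_0$ and to $1$ for $t\ge2t_0$. Then $\vartheta u=\cS(u\otimes\vartheta u)+\cE(\vartheta'u)$, so for $k\ge1$
\begin{equation}\label{e:cut}
\sup_t\|P_{2^k}(\vartheta u)\|_{L^2}\le C2^{-kd/2}\sup_t\|P_{2^k}(u\otimes\vartheta u)\|_{L^2}+C_{u,\vartheta}2^{-k}.
\end{equation}
For $\mu>0$, put $\nu_k=2^{-k/4}+\mu$ in case (i) and $\nu_k=2^{-k/4}+\mu/(k+1)$ in case (ii). The quantity
\[
X_\mu:=\sup_k\nu_k^{-1}\sup_t\|P_{2^k}(\vartheta u)\|_{L^2}
\]
is finite. Apply \eqref{e:product} with $f=u(t)$, $g=\vartheta(t)u(t)$ and $t\ge t_0$. The bounds below are uniform in $t$ and $\mu$, and $o(1)$ refers to $k\to\infty$.

We have $\sum_{j\le k+2}2^{j-k}\nu_j\lesssim\nu_k$, and $f_i\to0$ uniformly in $t$. So the first term in \eqref{e:product} is $o(1)X_\mu\nu_k$. In case (i), the second term is $\lesssim X_\mu\nu_k\sum_{i>k}f_i=o(1)X_\mu\nu_k$, because $u([0,T])$ is compact in $B^0_{2,1}$. In case (ii), for large $k$ it is $\lesssim c_dX_\mu\sum_{j>k}\nu_j/j\lesssim c_dX_\mu\nu_k$.

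If $c_d$ is small, there is thus $k_0$ independent of $\mu$ such that the right side of \eqref{e:cut} is at most $\frac12X_\mu\nu_k+C_{u,\vartheta}2^{-k}$ for $k\ge k_0$. For $k<k_0$ we use the $L^2$ bound on $u$. We get $X_\mu\le\frac12X_\mu+C'$ with $C'$ independent of $\mu$. Letting $\mu\to0$ shows that $\vartheta u$ is bounded in $B^{1/4}_{2,\infty}$.

By interpolation, $u\in C((0,T];L^p)$ for some $p>2$. By Lemma \ref{lem:sub}, $u$ is smooth on $(0,T)\times\bT^d$, so it satisfies the energy identity there. Since $u$ is bounded in $L^2$, it belongs to $L^2((0,T);H^\alpha)$. Hence it is the Leray solution.
\end{proof}

\section{Iterative procedure}\label{sec:iteration}

Our approximate solutions solve \eqref{e:NSE} with a force $-\Div F$, that is,
\begin{equation}\label{e:NSR}
u=e^{-tA}u(0)+\cS(u\odot u+F).
\end{equation}
Given a stress $G$, set
\begin{equation}\label{e:update}
w:=\cS G,\qquad\bar F:=F+G-w\odot w-2u\odot w .
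\end{equation}
If $(u,F)$ solves \eqref{e:NSR}, then so does $(u+w,\bar F)$. We say that a vector field $u$ and a stress $F$ on $[0,1]\times\Omega$ have \emph{size} $(\epsilon,\Lambda)$ if
\[
\|F\|_1\le\epsilon,\qquad\max\{[u]_2,\,[F]_1,\,\|\omega F\|_1\}\le\Lambda .
\]

\begin{prop}[Main iteration]\label{prop:main}
Let $\alpha=\alpha_d$ and $\kappa:=1/(200d)$. There are $\epsilon_*\in(0,\kappa)$ and $C_*$, depending only on $d$, with the following property. Let $0<\epsilon\le\epsilon_*$, and let $\Lambda\ge1/\epsilon$ be a power of $4$. Suppose that $(u,F)$ has size $(\epsilon,\Lambda)$, and that $F$ vanishes for $t$ outside an interval $[t_-,t_+]\subset[1/\Lambda,1-1/\Lambda]$. Then there are a stress $G\in L^\infty_tL^1_x$ and a power $\bar\Lambda$ of $4$ such that the fields \eqref{e:update} satisfy:
\begin{enumerate}
\item $w$ and $\bar F$ vanish for $t\notin[t_--1/\Lambda,\,t_++1/\Lambda]$;
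\item $(u+w,\bar F)$ has size $(\kappa\epsilon,\bar\Lambda)$, and $\Lambda^2\le\bar\Lambda\le\Lambda^{100d}e^{C_*/\epsilon}$;
\item $\|w\|_2\le C_*\epsilon^{1/2}$, and $b_N(w)\le C_*\epsilon\,\Gamma_N(1/\Lambda,1/\bar\Lambda)$ for all $N$.
\end{enumerate}
\end{prop}

For the second proposition, let $\cR$ be the anti-divergence operator on $\bT^d$ from \cite{DS}. It is a Fourier multiplier of order $-1$ with values in symmetric matrices, and $\Div\cR f=f$ when $f$ has mean zero.

\begin{prop}[Singular iteration]\label{prop:sing}
Let $\alpha>0$, $r>2$ and $\delta>0$, and let $Y_r$ be as in Theorem \ref{thm:sing}. Let $u$ be a smooth vector field and $R$ a smooth symmetric matrix field on $(0,\infty)\times\bT^d$. Let $\theta\in C_c^\infty((0,\infty);[0,1])$. There is a smooth, divergence-free, mean-zero field $w$, vanishing for $t\notin\supp\theta$, such that at every time
\begin{gather*}
\|w\|_{Y_r}+\|\cR(\partial_t+A)w\|_{\Hs}+\|\theta^2R+w\otimes w\|_{\Hs}+\Pi(u,w)\le\delta,\\
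\Pi(w,w)\lesssim\|R\|_{\Hs}+\delta .
\end{gather*}
\end{prop}

\section{Proofs of Main Theorems}\label{sec:thms}

\subsection{Proof of Theorem \ref{thm:L2} admitting Proposition \ref{prop:main}}

Translate time by $t_1$ and shrink the interval. We may then assume that $(t_1,t_2)=(0,T)$ with $T\le1$, and that $[v]_2<\infty$. Choose a stress $G_0\in C_c^\infty((T/3,2T/3)\times\Omega)$ such that
\[
z:=-\bP\Div G_0=\cS(\partial_t+A)G_0
\]
is not zero. For small $\tau>0$, put
\[
u_0:=v+\tau z,\qquad F_0:=\tau(\partial_t+A)G_0-\tau^2z\odot z-2\tau v\odot z .
\]
By \eqref{e:update}, this pair solves \eqref{e:NSR}. The fields $z$ and $AG_0$ and their gradients are $O(\langle x\rangle^{-d-1})$. So $(u_0,F_0)$ has size $(\epsilon_0,\Lambda_0)$, where $\epsilon_0=C_{v,G_0}\tau\le\epsilon_*$ and $\Lambda_0$ is any sufficiently large power of $4$.

Applying Proposition \ref{prop:main} repeatedly, we get solutions $(u_k,F_k)$ of \eqref{e:NSR} of size $(\epsilon_k,\Lambda_k)$, with $\epsilon_k=\kappa^k\epsilon_0$ and $u_{k+1}=u_k+w_k$. The hypotheses persist because $\Lambda_{k+1}\ge\Lambda_k^2\ge1/\epsilon_{k+1}$ and $\sum_k1/\Lambda_k\le2/\Lambda_0<T/3$. All the $w_k$ vanish outside one compact subinterval of $(0,T)$.

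The numbers $y_k:=\epsilon_k\log\Lambda_k$ satisfy $y_{k+1}\le\frac12y_k+\kappa C_*$. Hence $y_{k+1}\le3\kappa C_*$ for large $k$, which means that $\epsilon_k\le3C_*/\log\Lambda_{k+1}$. For such $k$,
\[
\log N\;b_N(w_k)\lesssim\frac{\log N}{\log\Lambda_{k+1}}\,\Gamma_N\Big(\frac1{\Lambda_k},\frac1{\Lambda_{k+1}}\Big)\lesssim\min\Big\{\frac N{\Lambda_k},\,1,\,\Big(\frac{\Lambda_{k+1}}N\Big)^{1/4}\Big\}.
\]
The sum over $k$ of the right side is bounded by an absolute constant. Each of the finitely many other values of $k$ has $b_N(w_k)=O(N^{-1/2})$. Therefore
\begin{equation}\label{e:sum}
\limsup_{N\to\infty}\ \log N\sum_kb_N(w_k)\le C_d .
\end{equation}
Each $P_Nw_k$ is continuous in time with values in $L^1$, so $w_k\in C_tB^{d/2}_{1,1}$. For $r>1$, the sequence $(1/\log N)_{N\ge2}$, indexed by dyadic $N$, lies in $\ell^r$. By \eqref{e:sum} and dominated convergence, $\sum_kw_k$ converges in $C_tB^{d/2}_{1,r}$ for all $r>1$.

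Since $B^{d/2}_{1,2}\hookrightarrow L^2$, the $u_k$ converge to some $u$ in $C([0,1];L^2)$. Hence $u_k\odot u_k+F_k\to u\odot u$ in $L^\infty_tL^1_x$. The operator $\cS$ is bounded on this space by Lemma \ref{lem:linear}(i) below, so $u$ is a mild solution. It agrees with $v$ near $t=0$ and near $t=T$. Extended by $v$ to all other times, it remains a mild solution. The bound \eqref{e:rate} follows from \eqref{e:sum} and the smoothness of $z$.

Finally,
\[
\|u-v-\tau z\|_1\lesssim\sum_k\epsilon_k\sum_NN^{-1}\min\{N/\Lambda_k,1\}\lesssim\Lambda_0^{-1/2}.
\]
So $u\ne v$ if $\Lambda_0$ is large. On the other hand, $\|u-v\|_2\le\tau\|z\|_2+C_*\sum_k\epsilon_k^{1/2}=O(\tau^{1/2})$. Letting $\tau\to0$ gives infinitely many solutions. \qed

\subsection{Proof of Theorem \ref{thm:sing} admitting Proposition \ref{prop:sing}}

The field $v:=e^{-tA}\uin$ is smooth for $t>0$. Let $w_0$ be smooth, divergence-free and of mean zero, with compact time support in $(0,T)$. We define $w_1,w_2,\dots$ inductively, writing
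\[
u_n:=v+w_0+\dots+w_n,\qquad R_n:=u_n\otimes u_n+\cR(\partial_t+A)(u_n-v).
\]
Let $w_n$ be given by Proposition \ref{prop:sing} for $(u_{n-1},R_{n-1})$, with $r=2+1/n$, $\delta=2^{-n}$, and a cutoff $\theta$ equal to $1$ on $[1/n,n]$. Then $\|R_n(t)\|_{\Hs}\le2^{1-n}$ for $t\in[1/n,n]$. The series $w:=\sum_{n\ge0}w_n$ converges in $C([0,T];Y_r)$ for all $r>2$, and $w(0)=0$. Put $u:=v+w$.

Fix $t>0$, and regard $(P_Nu_n\otimes P_Mu_n)_{N,M}$ as an element of $\ell^1(\Hs)$. Its increment at step $n$ has norm at most
\[
2\Pi(u_{n-1},w_n)+\Pi(w_n,w_n)\lesssim2^{-n}+\|R_{n-1}(t)\|_{\Hs},
\]
which is summable. Its entries converge to $P_Nu\otimes P_Mu$. Hence $\Pi(u,u)<\infty$, and $u_n\otimes u_n\to u\otimes u$ in $\Hs$. Since $R_n(t)\to0$,
\[
u\otimes u=-\sum_{n\ge0}\cR(\partial_t+A)w_n\qquad\text{for all }t>0 .
\]
The right side converges in $C([0,T];\Hs)$, and $-\cS\cR(\partial_t+A)w_n=w_n$. So $\cS(u\otimes u)=w$, and $u$ is a mild solution. Since $w_0$ is arbitrary and $\sup_t\|w-w_0\|_{Y_3}\le1$, there are infinitely many such solutions. \qed

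\subsection{Proof of Theorem \ref{thm:class}}

Suppose that $X$ does not embed into $L^2$. Then, for some $r'>2$, it contains $B^{d/2}_{1,r'}$ if $q\le2$, and $B^0_{\infty,r'}$ if $q\ge2$. Since $e^{-tA}\uin\in C([0,T];X)$, part (i) follows from Theorem \ref{thm:sing}.

For part (ii), it remains to consider $X\hookrightarrow L^2$. If $\alpha>\alpha_d$, Lemma \ref{lem:sub} gives uniqueness. If $\alpha=\alpha_d$, there are three cases.
\begin{itemize}
\item Suppose that $s>s_q$, or that $s=0$, $q>2$ and $r\le2$. Then $C([0,T];X)\subset C([0,T];L^p)$ for some $p>2$, and Lemma \ref{lem:sub} gives uniqueness.
\item Suppose that $s=s_q$, $q\le2$ and $r=1$. Then $X\hookrightarrow B^0_{2,1}$, and Theorem \ref{thm:unique}(i) gives uniqueness.
\item Suppose that $s=s_q$, $q\le2$ and $1<r\le2$. The Leray solution lies in $C([0,T];X)$ by Lemma \ref{lem:persist}, and $B^{d/2}_{1,r}\hookrightarrow X$. Theorem \ref{thm:L2} with $t_2=T$ gives infinitely many solutions in $C([0,T];X)$. \qed
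\end{itemize}

\section{Convex integration}\label{sec:ci}

This section sets up the building blocks for Proposition \ref{prop:main}. Throughout Sections \ref{sec:ci}--\ref{sec:pf-main},
\[
\boxed{2\alpha=1+\frac d2,\qquad\frac1{p_\pm}:=\frac12\mp\frac1{4d}.}
\]
Every length scale is a negative power of $4$, so its $2\alpha$-th power is a negative power of $2$.

\subsection{Linear estimates}

The exponents $p_-<2<p_+$ are conjugate. Bernstein's inequality gives $\|P_Nw\|_2\lesssim b_N(w)$ and $\|P_Nw\|_{p_\pm}\lesssim N^{\pm1/4}b_N(w)$. Hence, if $b_N(w)\le\epsilon\Gamma_N(h,\ell)$ for all $N$, then
\begin{equation}\label{e:envelope}
\|w\|_{p_-}\lesssim\epsilon h^{1/4},\qquad\|w\|_{p_+}\lesssim\epsilon\ell^{-1/4},\qquad[w]_2\lesssim\epsilon\ell^{-1/2}.
\end{equation}

Let $K_N(t,x)$ be the kernel of either $P_Ne^{-tA}\bP\Div$ or $NP_Ne^{-tA}$. For $0<t\le1$,
\begin{equation}\label{e:kernel}
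|K_N|+N^{-1}|\nabla K_N|+N^{-2\alpha}|\partial_tK_N|\lesssim N^{d+1}e^{-cN^{2\alpha}t}\langle N|x|\rangle^{-d-1}.
\end{equation}
On $\bR^d$ with $N\ge2$, this follows by rescaling a smooth symbol supported in an annulus. For $N=1$, the symbols have compact support, and up to a smooth term their derivatives of order $j$ are $O(|\xi|^{1-j})$. This gives the decay $\langle x\rangle^{-d-1}$. The bound on $\bT^d$ follows by periodization.

We call a stress $H$ on $[0,\infty)\times\Omega$ \emph{$(\epsilon,h)$-balanced} if it is a finite sum $\sum_iH_i$ such that
\begin{itemize}
\item $\sum_i\|H_i(t)\|_{L^1}\le\epsilon$ for almost every $t$, and $\iint H_i\,dx\,dt=0$ for each $i$;
\item $H_i$ is supported in $I_i\times B_i$, where $I_i$ is an interval of length at most $h^{2\alpha}$ and $\diam B_i\le h$.
\end{itemize}

\begin{lemma}\label{lem:linear}
Let $H$ be a stress.
\begin{enumerate}
\item $b_N(\cS H)\lesssim\min\{\|H\|_1,N^{-1/2}[H]_1\}$, and $[\cE H]_1\lesssim[H]_1$.
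\item If $H$ is $(\epsilon,h)$-balanced, then $b_N(\cS H)\lesssim\epsilon Nh$ and $\|\cE H\|_1\lesssim\epsilon h$.
\item $\|\omega\,\cS H\|_{p_-}+\|\omega\,\cE H\|_1\lesssim\|\omega H\|_1$.
\end{enumerate}
In particular, if $H$ is $(C\epsilon,Ch)$-balanced and $[H]_1\le C\epsilon\ell^{-1/2}$, then $b_N(\cS H)\lesssim_C\epsilon\Gamma_N(h,\ell)$.
\end{lemma}

\begin{proof}
By \eqref{e:kernel}, $\int_0^1\|K_N(t)\|_{L^1}dt\lesssim N^{1-2\alpha}=N^{-d/2}$. This gives (i).

For (ii), we may assume that $Nh\le1$. Fix $t\le1$. If $I_i\subset[0,t]$, pick $(\tau_i,y_i)\in I_i\times B_i$. Since $H_i$ has integral zero, we may subtract $K_N(t-\tau_i,x-y_i)$ from the kernel $K_N(t-\tau,x-y)$ that acts on it. For $(\tau,y)\in I_i\times B_i$, the difference has $L^1_x$ norm $\lesssim N^2h\,e^{-cN^{2\alpha}(t-\tau)}$. So these pieces contribute $\lesssim\epsilon N^{2-2\alpha}h$ in total. The other pieces act only through times $\tau\in[t-h^{2\alpha},t]$, and they contribute $\lesssim\epsilon Nh^{2\alpha}\le\epsilon N^{2-2\alpha}h$. Thus, for all $N$,
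\[
\|P_N\cS H\|_1+N\|P_N\cE H\|_1\lesssim\epsilon N^{-d/2}\,Nh,
\]
which gives both claims.

For (iii), use $\omega(x)\lesssim\omega(x-y)\omega(y)$ and Young's inequality, together with $\int_0^1\|\omega K_N\|_{L^{p_-}}dt\lesssim N^{-1/4}$ and $\int_0^1\|\omega K_N\|_{L^1}dt\lesssim N^{-d/2}$. Then sum over $N$.
\end{proof}

\subsection{Pulses}

For $L>0$, define on $\bR\times\bR^d$
\[
Q:=[-\tfrac L2,\tfrac L2]\times[-\tfrac12,\tfrac12]^{d-1},\qquad\varphi:=L^{-1}\mathbf 1_{[0,1)\times Q},\qquad\Phi:=\varphi\,e_1\odot e_1,\qquad V:=\cS\Phi .
\]
We call $\Phi$ the \emph{pulse}. The flow $V$ is extended by zero to $t<0$.

\begin{lemma}[Positive feedback]\label{lem:pulse}
There are $L>0$ and $\gamma>0$, depending only on $d$, such that $\|V(t)\|_{L^2}\lesssim(1+t)^{-1}$ for $t\ge0$ and
\[
\int_0^\infty\!\!\int_{\bR^d}V\odot V\,dx\,dt=\gamma\,e_1\odot e_1 .
\]
\end{lemma}

\begin{proof}
Write $\xi=(\xi_1,\xi')$, $\lambda=|2\pi\xi|^{2\alpha}$ and $g(\xi')=\prod_{j\ge2}\frac{\sin\pi\xi_j}{\pi\xi_j}$. Then
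\[
\widehat V(t,\xi)=-\frac{2i}L\sin(\pi L\xi_1)\,g(\xi')\Big(e_1-\frac{\xi_1\xi}{|\xi|^2}\Big)\int_0^{\min\{t,1\}}e^{-(t-\tau)\lambda}d\tau .
\]
So $|\widehat V|\lesssim_L\min\{|\xi|,|\xi|^{-2\alpha}\}e^{-(t-1)_+\lambda}$. Since $4\alpha=d+2$, Plancherel's theorem gives the decay.

The matrix $\iint V\otimes V$ is invariant under the coordinate reflections and under permutations of $x_2,\dots,x_d$. Hence $\iint V\odot V=\gamma(L)\,e_1\odot e_1$, where $\gamma(L)=\iint(V_1^2-V_2^2)$. We need $\gamma(L)>0$ for some $L$. We have
\[
\int_0^\infty\Big(\int_0^{\min\{t,1\}}e^{-(t-\tau)\lambda}d\tau\Big)^2dt=\frac1{2\lambda}\int_0^1\!\!\int_0^1e^{-\lambda|\tau-\tau'|}d\tau\,d\tau'=:\frac{\beta(|\xi|)}{|\xi|^2}.
\]
Since $\alpha\ge1$, the function $\beta$ is strictly decreasing. Also $\beta(|\xi|)/|\xi|\lesssim\min\{|\xi|^{-d/2},|\xi|^{-d-1}\}$, which is integrable on $\bR^d$. By Plancherel's theorem and $\xi_2^2\le|\xi'|^2$,
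\[
\gamma(L)\ge\gamma_0(L):=\int_{\bR^d}\frac{4\sin^2(\pi L\xi_1)}{L^2}\,g(\xi')^2\beta(|\xi|)\,\frac{|\xi'|^2(|\xi'|^2-\xi_1^2)}{|\xi|^6}\,d\xi .
\]
Since $\int_0^\infty4L^{-2}\sin^2(\pi L\xi_1)\,dL=2\pi^2|\xi_1|$, Fubini's theorem gives
\[
\int_0^\infty\gamma_0(L)\,dL=2\pi^2\int_{\bR^{d-1}}g(\xi')^2|\xi'|^2\int_\bR\beta(|\xi|)\,\frac{|\xi_1|(|\xi'|^2-\xi_1^2)}{|\xi|^6}\,d\xi_1\,d\xi'.
\]
Now
\[
\int_0^\infty\frac{y(1-y^2)}{(1+y^2)^3}\,dy=\Big[\frac{y^2}{2(1+y^2)^2}\Big]_0^\infty=0 .
\]
So in the inner integral we may replace $\beta(|\xi|)$ by $\beta(|\xi|)-\beta(\sqrt2|\xi'|)$. This difference has the sign of $|\xi'|^2-\xi_1^2$. The inner integral is therefore positive for all $\xi'\ne0$, and $\gamma_0(L)>0$ for some $L$.
\end{proof}

From now on $L$ and $\gamma$ are fixed, and $c_0:=\min\{L,1\}$.

\subsection{Trains of pulses}

A \emph{train} $\cT$ of scale $\ell$ consists of finitely many integers $j\ge0$, each with a centre $x_j\in\Omega$ and an orthogonal matrix $O_j$. The interval $[j\ell^{2\alpha},(j+1)\ell^{2\alpha})$ is called \emph{slot} $j$. For a stress $\Psi$ and a vector field $U$ on $\bR\times\bR^d$ that vanish for $t<0$, put
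\begin{align*}
\Psi^\cT(t,x)&:=\ell^{-d}\sum_jO_j\,\Psi\big(\ell^{-2\alpha}t-j,\ \ell^{-1}O_j^\top(x-x_j)\big)\,O_j^\top,\\
U^\cT(t,x)&:=\ell^{-d/2}\sum_jO_j\,U\big(\ell^{-2\alpha}t-j,\ \ell^{-1}O_j^\top(x-x_j)\big).
\end{align*}
On $\bT^d$ each summand is periodized. At most one summand of $\Phi^\cT$ is non-zero at any time, so
\begin{equation}\label{e:train}
\|\Phi^\cT\|_1\le1,\qquad[\Phi^\cT]_1\lesssim\ell^{-1/2},\qquad b_N(\cS\Phi^\cT)\lesssim\min\{1,(N\ell)^{-1/2}\}.
\end{equation}
Let $m$ be a power of $4$. We call $\cT$ \emph{$m$-sparse} if $m^3\ell\le1$ and
\[
|x_i-x_j|\ge c_0m^2\ell\qquad\text{whenever }0<|i-j|<m^d .
\]
A sparse train puts little energy at intermediate frequencies.

\begin{lemma}\label{lem:sparse}
If $\cT$ is $m$-sparse of scale $\ell$ and $N\ell\le1$, then
\[
\|P_N\cS\Phi^\cT\|_2\lesssim(Nm^3\ell)^{-1}+m^{-1}+N\ell .
\]
\end{lemma}

\begin{proof}
By \eqref{e:train}, we may assume that $Nm^3\ell\ge1$. By \eqref{e:kernel},
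\[
|P_N\cS\Phi^\cT(t,x)|\lesssim N^{d/2}(N\ell)^{2\alpha}\sum_{j\le\ell^{-2\alpha}t}e^{-cN^{2\alpha}(t-j\ell^{2\alpha})}\langle N|x-x_j|\rangle^{-d-1}.
\]
Split the integers $j\le\ell^{-2\alpha}t$ into blocks of $m^d$ consecutive ones, numbered $b=0,1,\dots$ backwards in time. On block $b$ the exponential is at most $\exp(-cb\,m^d(N\ell)^{2\alpha})$. By sparseness, the last factor has sum $\lesssim1+(Nm^2\ell)^{-d}$ over each block. Hence
\[
N^{-d/2}\|P_N\cS\Phi^\cT\|_\infty\lesssim\big((N\ell)^{2\alpha}+m^{-d}\big)\big(1+(Nm^2\ell)^{-d}\big).
\]
If $Nm^2\ell\le1$, then $(N\ell)^{2\alpha}\le m^{-4\alpha}\le m^{-d}$. So in all cases the right side is $\lesssim(N\ell)^{2\alpha}+m^{-d}+(Nm^3\ell)^{-d}$. Interpolate with $\|P_N\cS\Phi^\cT\|_1\lesssim N^{-d/2}$, and use $\alpha\ge1$ and $d\ge2$.
\end{proof}

\subsection{Refinement}

Let $m$ be large, and let $\cT$ be $m$-sparse of scale $\ell$. Its \emph{refinement} $\cT'$ is the following train of scale $\ell':=\ell/m^3$. For each $j$ in $\cT$, cut the box $x_j+\ell O_jQ$ into $m^d$ translates of $(\ell/m)O_jQ$, and number them by the residues modulo $m^d$. Slot $j$ of $\cT$ consists of $m^{6\alpha}$ slots of scale $\ell'$. To each such slot $i$, assign the matrix $O_j$ and the centre of the sub-box numbered $i\bmod m^d$.

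\begin{lemma}\label{lem:refine}
The train $\cT'$ is $m$-sparse, and $\Phi^{\cT'}-\Phi^\cT$ is $(2,C\ell/m)$-balanced.
\end{lemma}

\begin{proof}
Let $0<|i-i'|<m^d$. If both slots lie in one slot of $\cT$, they use different sub-boxes. Their centres are then at least $c_0\ell/m=c_0m^2\ell'$ apart. Otherwise they lie in consecutive slots of $\cT$, and their centres are at least $c_0m^2\ell-\ell\diam Q\ge\ell$ apart.

The integer $m^{6\alpha}$ is a multiple of $m^d$. So each slot of $\cT$ is a union of cycles of $m^d$ short slots, and each cycle lasts $m^d\ell'^{2\alpha}\le(\ell/m)^{2\alpha}$. The product of a cycle and a sub-box contains exactly one pulse of $\cT'$. On this product, $\Phi^{\cT'}$ and $\Phi^\cT$ both have integral $\ell'^{2\alpha}\,O_je_1\odot O_je_1$.
\end{proof}

\section{Estimates on the perturbation and the stress}\label{sec:est}

\subsection{Lowering the amplitude of a train}

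\begin{prop}\label{prop:step}
For each $\delta>0$ there are $m_\delta,a_\delta>0$ and a bounded, compactly supported stress $\Psi$ on $[0,\infty)\times\bR^d$ with the following property. Let $m\ge m_\delta$ and $0<a\le a_\delta$. Let $\cT$ be $m$-sparse of scale $\ell$, with refinement $\cT'$ of scale $\ell'$. Put
\[
H:=a(\Phi^{\cT'}-\Phi^\cT)+a^2\Psi^{\cT'},\qquad W:=\cS H .
\]
Then $H$ is $(Ca,C\ell/m)$-balanced and $[H]_1\le Ca\,\ell'^{-1/2}$, with $C$ depending only on $d$. Moreover,
\begin{equation}\label{e:step}
\big\|a\Phi^\cT+H-W\odot W-(a-\gamma a^2)\Phi^{\cT'}\big\|_1\le\delta a^2 .
\end{equation}
\end{prop}

\begin{proof}
We first choose a small negative power $\eta$ of $2$, and then take $m$ large and $a$ small in terms of $\eta$.

\emph{Step 1: truncation of $V$.} Let $V_\eta:=(P_{\le1/\eta}-P_{\le\eta})V$. Its spectrum lies in an annulus. So it is smooth and rapidly decreasing in $x$, and exponentially decreasing in $t$. Choose $\rho\ge1/\eta$ so large that $U:=\mathbf 1_{\{t<\rho\}}\chi(x/\rho)V_\eta$ satisfies
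\[
\sum_{k\in\bZ^{d+1}}\ \sup_{k+[0,1)^{d+1}}|V_\eta-U|\le\eta .
\]
The triangle inequality gives $\|V_\eta^{\cT'}-U^{\cT'}\|_2\le\eta$.

Take $m$ so large that $m^d>\rho$ and $c_0m^2>2\rho$. Since $\cT'$ is $m$-sparse, the summands of $U^{\cT'}$ have disjoint supports in space-time, and so do their periodic copies. Using $\|U(t)\|_{L^2}\le\|V(t)\|_{L^2}$ and Lemma \ref{lem:pulse}, we get
\begin{equation}\label{e:disjoint}
U^{\cT'}\odot U^{\cT'}=(U\odot U)^{\cT'},\qquad\|U^{\cT'}\|_2^2\le\sup_t\sum_{j\in\bZ}\|V(t-j)\|_{L^2}^2\lesssim1 .
\end{equation}

\emph{Step 2: the principal part.} Let $Y:=\cS(\Phi^{\cT'}-\Phi^\cT)$ and $N_1:=m^{1/2}/\ell$. For large $m$ we have $N_1\le\eta/\ell'$. By scaling, rotation invariance and the relation $2\alpha-1=d/2$,
\[
V_\eta^{\cT'}=\sum_{\eta<N\ell'\le1/\eta}P_N\cS\Phi^{\cT'} .
\]
Consequently,
\[
Y-V_\eta^{\cT'}=\sum_{N\le N_1}P_NY-\sum_{N>N_1}P_N\cS\Phi^\cT+\sum_{N_1<N\le\eta/\ell'}P_N\cS\Phi^{\cT'}+\sum_{N\ell'>1/\eta}P_N\cS\Phi^{\cT'} .
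\]
We estimate the four sums in $\|\cdot\|_2$. The first is $O(m^{-1/2})$ by Lemmas \ref{lem:refine} and \ref{lem:linear}(ii). By \eqref{e:train}, the second is $O(m^{-1/4})$ and the fourth is $O(\eta^{1/2})$. By Lemma \ref{lem:sparse}, the third is $O(m^{-1/2}+m^{-1}\log m+\eta)$. Thus $\|Y-U^{\cT'}\|_2\lesssim\eta^{1/2}$ for large $m$, and \eqref{e:disjoint} gives
\begin{equation}\label{e:YY}
\|Y\|_2\lesssim1,\qquad\|Y\odot Y-(U\odot U)^{\cT'}\|_1\lesssim\eta^{1/2}.
\end{equation}

\emph{Step 3: the corrector.} Put
\[
M_\eta:=\iint U\odot U\,dx\,dt,\qquad\Psi:=U\odot U-\varphi M_\eta .
\]
As $\eta\to0$, we have $U\to V$ in $L^2_{t,x}$. So $M_\eta\to\gamma\,e_1\odot e_1$ by Lemma \ref{lem:pulse}.

The stress $\Psi$ is bounded, has compact support and integral zero, and has bounded variation in $x$ uniformly in $t$. So $\Psi^{\cT'}$ is $(C_\eta,C_\eta\ell')$-balanced, and $[\Psi^{\cT'}]_1\le C_\eta\ell'^{-1/2}$. Together with Lemma \ref{lem:refine} and \eqref{e:train}, this proves the assertions on $H$ once $aC_\eta\le1$ and $m^2\ge C_\eta$. By Lemma \ref{lem:linear} we also have $\|\cS\Psi^{\cT'}\|_2\lesssim_\eta\sum_N\Gamma_N(\ell',\ell')\lesssim1$. Hence
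\[
\|W\odot W-a^2Y\odot Y\|_1\lesssim_\eta a^3 .
\]
The stress in \eqref{e:step} equals
\[
a^2\big(\varphi(\gamma\,e_1\odot e_1-M_\eta)\big)^{\cT'}+a^2\big((U\odot U)^{\cT'}-Y\odot Y\big)+\big(a^2Y\odot Y-W\odot W\big).
\]
By \eqref{e:YY}, its norm is at most $a^2\big(|\gamma\,e_1\odot e_1-M_\eta|+C\eta^{1/2}+C'_\eta a\big)$. This is at most $\delta a^2$ if $\eta$ and then $a$ are small enough.
\end{proof}

\subsection{Turning a stress into a train}

\begin{prop}\label{prop:sample}
Let $F$, $\epsilon$ and $\Lambda$ be as in Proposition \ref{prop:main}, with $\epsilon_*$ small. Put
\[
h:=\Lambda^{-8},\qquad n:=\Lambda^{14d},\qquad\ell_0:=h/n^3,\qquad a_0:=2d\epsilon .
\]
There are an $n$-sparse train $\cT_0$ of scale $\ell_0$ and a $(C\epsilon,Ch)$-balanced stress $H_*$ such that
\[
\|F+H_*-a_0\Phi^{\cT_0}\|_1\lesssim\epsilon^2,\qquad[H_*]_1\lesssim\epsilon\ell_0^{-1/2},\qquad\|\cS H_*\|_2\lesssim\epsilon .
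\]
Both $H_*$ and $\Phi^{\cT_0}$ are supported in $[t_--h,t_++h]\times\{|x|\le2\Lambda^6\}$.
\end{prop}

\begin{proof}
Let $F':=\chi(x/\Lambda^6)F$ on $\bR^d$, and $F':=F$ on $\bT^d$. Since $\epsilon\Lambda\ge1$,
\[
\|F-F'\|_1\lesssim\Lambda^{-3}\|\omega F\|_1\le\epsilon^2,\qquad[F']_1\lesssim\Lambda\le\epsilon h^{-1/2}.
\]
Partition $[0,1)\times\Omega$ into cells $I\times B$, where $I$ is a grid interval of length $h^{2\alpha}$ and $B$ is a grid cube of side $h$. Keep only the cells that meet the support of $F'$. For each $I$ there are $O(n)$ of them.

Fix $I$. For each $B$, let $f_{B,1},\dots,f_{B,d}$ be an orthonormal eigenbasis of the trace-free matrix $M_B:=|I|^{-1}\iint_{I\times B}F'$. Since $\sum_if_{B,i}\odot f_{B,i}=0$, we may subtract the least eigenvalue from all the eigenvalues and write
\[
M_B=\sum_{i=1}^d\mu_{B,i}\,f_{B,i}\odot f_{B,i},\qquad0\le\mu_{B,i}\le2|M_B| .
\]
In particular, $\sum_{B,i}\mu_{B,i}\le a_0$. The interval $I$ consists of $Z:=n^{6\alpha}$ slots of scale $\ell_0$. Give $\lfloor Z\mu_{B,i}/a_0\rfloor$ of them to each pair $(B,i)$, and leave the others unused.

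Cut each $B$ into $n^d$ cubes of side $h/n$, numbered by the residues modulo $n^d$. If slot $j$ is given to $(B,i)$, let $x_j$ be the centre of the sub-cube of $B$ numbered $j\bmod n^d$, and choose $O_j$ with $O_je_1=f_{B,i}$. Doing this for all $I$ defines $\cT_0$. If $0<|j-j'|<n^d$, then $x_j$ and $x_{j'}$ are distinct points of a grid of spacing $h/n=n^2\ell_0$. So $\cT_0$ is $n$-sparse. Each pulse is supported in its own cell.

Define $H_*:=a_0\Phi^{\cT_0}+E-F'$, where $E$ is constant on each cell and is chosen so that $H_*$ has integral zero there. The stress $E$ comes only from the rounding, so $|E|\le h^{-d}da_0/Z$. Hence $\|E\|_1\lesssim n\epsilon/Z\le\epsilon^2$ and $[E]_1\lesssim\epsilon h^{-1/2}$. With \eqref{e:train}, this proves every assertion except the $L^2$ bound.

For that bound, Lemma \ref{lem:linear} gives
\[
\sum_{Nh\le1}\|P_N\cS H_*\|_2+\sum_{Nh>1}\|P_N\cS(E-F')\|_2\lesssim\epsilon .
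\]
By Lemma \ref{lem:sparse} and \eqref{e:train},
\[
\sum_{Nh>1}\|P_N\cS\Phi^{\cT_0}\|_2\lesssim\sum_{1/h<N\le1/\ell_0}\Big(\frac1{Nh}+\frac1n+N\ell_0\Big)+\sum_{N\ell_0>1}(N\ell_0)^{-1/2}\lesssim1,
\]
because the first sum on the right has $3\log_2n$ terms.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:pf-main}

Apply Proposition \ref{prop:step} with $\delta:=\gamma\kappa/(8d)$. Below we fix a power $m\ge m_\delta$ of $4$, and then take $\epsilon_*$ small. These choices depend only on $d$. In particular, with the notation of Proposition \ref{prop:sample}, we may assume that $a_0\le\min\{a_\delta,1/(2\gamma)\}$ and $n\ge m$. Then $\cT_0$ is $m$-sparse.

\emph{Step 1: the cascade.} Let $\cT_{j+1}$ be the refinement of $\cT_j$, so that $\cT_j$ has scale $\ell_j=\ell_0m^{-3j}$. Put
\[
a_{j+1}:=a_j-\gamma a_j^2,\qquad J:=\Big\lceil\frac4{\gamma\kappa\epsilon}\Big\rceil .
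\]
The $a_j$ are positive and decreasing, and $1/a_{j+1}\ge1/a_j+\gamma$. Hence
\begin{equation}\label{e:aj}
a_J\le\frac{\kappa\epsilon}4,\qquad\sum_ja_j^2\le\frac{a_0}\gamma .
\end{equation}
For $0\le j<J$, let $H_j$ and $W_j$ be given by Proposition \ref{prop:step} for $\cT_j$ and $a_j$. Put
\[
W_*:=\cS H_*,\qquad H:=H_*+\sum_{j<J}H_j,\qquad W:=\cS H .
\]
By Lemma \ref{lem:linear}, with constants independent of $m$,
\begin{equation}\label{e:Wj}
b_N(W_*)\lesssim\epsilon\,\Gamma_N(h,\ell_0),\qquad b_N(W_j)\lesssim a_j\Gamma_N(\ell_j/m,\ell_{j+1}).
\end{equation}
The ranges of $N$ on which these functions $\Gamma_N$ equal $1$ are disjoint, and the tails are geometric. Summing \eqref{e:Wj}, and summing the corresponding bounds for $\cE H_j$ and $[H_j]_1$, we get
\begin{equation}\label{e:W}
b_N(W)\lesssim\epsilon\,\Gamma_N(h,\ell_J),\qquad\|\cE H\|_1\lesssim\epsilon h,\qquad[H]_1\lesssim\epsilon\ell_J^{-1/2}.
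\end{equation}
Summation by parts gives $\|\sum_{j<J}a_j(\Phi^{\cT_{j+1}}-\Phi^{\cT_j})\|_1\le2a_0$. Since $\Psi$ is now fixed, $\sum_ja_j^2\|\Psi^{\cT_{j+1}}\|_1\lesssim\epsilon$ by \eqref{e:aj}. Thus
\begin{equation}\label{e:H}
\|H\|_1\lesssim\epsilon,\qquad\supp H\subset[t_--2h,t_++2h]\times\{|x|\le3\Lambda^6\}.
\end{equation}

\emph{Step 2: the main error.} We have the identity
\begin{align*}
F+H-W\odot W={}&a_J\Phi^{\cT_J}+\sum_{j<J}\big(a_j\Phi^{\cT_j}+H_j-W_j\odot W_j-a_{j+1}\Phi^{\cT_{j+1}}\big)\\
&-2\sum_{i<j<J}W_i\odot W_j\\
&+\big(F+H_*-a_0\Phi^{\cT_0}\big)-W_*\odot W_*-2\sum_{j<J}W_*\odot W_j .
\end{align*}
By \eqref{e:step} and \eqref{e:aj}, the first line has norm at most $\kappa\epsilon/4+\delta a_0/\gamma=\kappa\epsilon/2$. For $i<j$, \eqref{e:envelope} and \eqref{e:Wj} give
\[
\|W_i\odot W_j\|_1\le\|W_i\|_{p_+}\|W_j\|_{p_-}\lesssim a_i^2\,m^{-1/4}\,m^{-3(j-i-1)/4}.
\]
So the second line is $O(m^{-1/4}\epsilon)$. We fix $m$ so that its norm is at most $\kappa\epsilon/4$. In the same way, $\|W_*\odot W_j\|_1\lesssim\epsilon^2m^{-3j/4}$. With Proposition \ref{prop:sample}, this shows that the third line is $O(\epsilon^2)$. Altogether,
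\begin{equation}\label{e:error}
\|F+H-W\odot W\|_1\le\tfrac34\kappa\epsilon+C\epsilon^2 .
\end{equation}
Combining this with \eqref{e:H}, we obtain
\begin{equation}\label{e:WL2}
\|W\|_2^2\simeq\|W\odot W\|_1\lesssim\epsilon .
\end{equation}

\emph{Step 3: localization in time.} Let $0\le\vartheta(t)\le1$ be smooth, equal to $1$ for $t\le t_++1/(2\Lambda)$ and to $0$ for $t\ge t_++1/\Lambda$, with $|\vartheta'|\lesssim\Lambda$. Define
\[
G:=H+\vartheta'\,\cE H .
\]
Since $\vartheta=1$ on the supports of $F$ and $H$, we have $\cE G=\vartheta\,\cE H$. The fields \eqref{e:update} are therefore
\[
w=\vartheta W,\qquad\bar F=\vartheta^2(F+H-W\odot W)+\vartheta'\,\cE H-2u\odot w .
\]
This proves (i). We have $\|u\|_{p_+}\lesssim[u]_2\le\Lambda$, so \eqref{e:envelope} and \eqref{e:W} give
\[
\|\vartheta'\,\cE H\|_1+\|u\odot w\|_1\lesssim\Lambda\epsilon h+\Lambda\epsilon h^{1/4}\lesssim\epsilon/\Lambda\le\epsilon^2 .
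\]
Together with \eqref{e:error}, this yields $\|\bar F\|_1\le\kappa\epsilon$ if $\epsilon_*$ is small.

\emph{Step 4: the new frequency.} By \eqref{e:envelope}, \eqref{e:W}, \eqref{e:H} and Lemma \ref{lem:linear},
\[
[w]_2\lesssim\ell_J^{-1/2},\qquad[G]_1\lesssim\Lambda\ell_J^{-1/2},\qquad\|\omega G\|_1\lesssim\Lambda^4,\qquad\|\omega w\|_{p_-}\lesssim\Lambda^3 .
\]
Recall that $\bar F=F+G-(w+2u)\odot w$ and that $\ell_J\le\Lambda^{-8}$. Hence
\begin{align*}
[\bar F]_1&\le[F]_1+[G]_1+[w+2u]_2[w]_2\lesssim\ell_J^{-1},\\
\|\omega\bar F\|_1&\le\|\omega F\|_1+\|\omega G\|_1+\|w+2u\|_{p_+}\|\omega w\|_{p_-}\lesssim\ell_J^{-1},
\end{align*}
and also $[u+w]_2\lesssim\ell_J^{-1}$. If $\epsilon_*$ is small, these three quantities are at most
\[
\bar\Lambda:=\ell_J^{-2}=\Lambda^{16+84d}\,m^{6J}.
\]
Since $J\lesssim1/\epsilon$, this proves (ii). Finally, (iii) follows from \eqref{e:WL2} and \eqref{e:W}, because $h\le1/\Lambda$ and $\ell_J\ge1/\bar\Lambda$. \qed

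\section{Proof of Proposition \ref{prop:sing}}\label{sec:pf-sing}

Here $\Omega=\bT^d$, and $\alpha>0$ is arbitrary. If the spectrum of $G\in L^1$ avoids $\{0<|\xi|<\rho\}$, where $\rho\ge1$, then
\begin{equation}\label{e:high}
\|G\|_{\Hs}\lesssim\rho^{d/2-\sigma}\|G\|_{L^1}\le\rho^{-2}\|G\|_{L^1}.
\end{equation}
Apply this to $P_Nf\otimes P_Mg$. Take $\rho\simeq\max\{N,M\}$ if the ratio of $N$ and $M$ is at least $8$, and $\rho=1$ otherwise. Summing, we get
\begin{equation}\label{e:Pi}
\Pi(f,g)\lesssim\min\big\{\|f\|_{L^2}\|g\|_{L^2},\ \|f\|_{H^1}\|g\|_{H^{-1}}\big\}.
\end{equation}

\emph{Step 1: amplitudes.} Let $\cK$ consist of the unit vectors $e_i$ and $(e_i\pm e_j)/\sqrt2$, $i<j$. Then $\sum_{k\in\cK}k\otimes k=dI$, and the matrices $k\otimes k$ span the symmetric matrices. Fix linear forms $\lambda_k$ such that $R=\sum_k\lambda_k(R)\,k\otimes k$ for all symmetric $R$. Let $c$ be a constant larger than every $|\lambda_k(R)|$ on $\supp\theta\times\bT^d$. The functions $a_k:=\theta\,(c-\lambda_k(R))^{1/2}$, extended by zero, are smooth. Since constants vanish in $\Hs$,
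\begin{equation}\label{e:amp}
\sum_ka_k^2\,k\otimes k=-\theta^2R\ \text{ in }\Hs,\qquad\|a_k^2\|_{\Hs}\lesssim\|R\|_{\Hs}.
\end{equation}

\emph{Step 2: wave packets.} Let $n$ be a large power of $4$, let $N\ge n^2$, and put $\tilde a_k:=P_{\le\sqrt n}\,a_k$. If $Y_r=B^0_{\infty,r}$, let $g_N:=1$. If $Y_r=B^{d/2}_{1,r}$, let $g_N$ be the $L^2$-normalized positive multiple of
\[
\sum_{j\in\bZ^d}\chi(n^2j/N)\,e^{2\pi inj\cdot x};
\]
in this case $\|g_N\|_{L^1}\lesssim(n^2/N)^{d/2}$. In both cases $g_N$ is real, with spectrum in $n\bZ^d\cap B(0,N/n)$. Choose a unit vector $k^\perp$ orthogonal to $k$, and a lattice point $\xi_{k,N}$ nearest to $\frac7{10}Nk^\perp$. Define
\[
\widetilde W_{k,N}:=\sqrt2\,\tilde a_k\,g_N\cos(2\pi\xi_{k,N}\cdot x)\,k,\qquad W_{k,N}:=\bP\widetilde W_{k,N}.
\]
Their spectrum lies within $O(N/n)$ of $\pm\frac7{10}Nk^\perp$. For large $n$ it is contained in $\{N/2<|\xi|<9N/10\}$. Hence $P_NW_{k,N}=W_{k,N}$, and all other dyadic blocks of $W_{k,N}$ vanish.

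On this spectrum $|\xi\cdot k|/|\xi|\lesssim1/n$, so $\|W_{k,N}-\widetilde W_{k,N}\|_{L^2}\lesssim n^{-1}\|a_k\|_{L^\infty}$. Moreover,
\[
\widetilde W_{k,N}\otimes\widetilde W_{k,N}-\tilde a_k^2\,k\otimes k=\tilde a_k^2\big(g_N^2-1+g_N^2\cos(4\pi\xi_{k,N}\cdot x)\big)\,k\otimes k .
\]
The right side has $L^1$ norm $\lesssim\|a_k\|_{L^\infty}^2$, and its spectrum avoids $B(0,n/2)$. Also $\tilde a_k\to a_k$ uniformly as $n\to\infty$. Given $\delta'>0$, we can therefore use \eqref{e:high} to fix $n$ so that
\begin{equation}\label{e:packet}
\|W_{k,N}\otimes W_{k,N}-a_k^2\,k\otimes k\|_{\Hs}\le\delta'\qquad\text{for all }t,\ k\text{ and }N\ge n^2 .
\end{equation}
On functions with spectrum in a dyadic annulus, $\bP$ is bounded in $L^1$ and $L^\infty$. Hence there is a constant $D$, independent of $N$ and $t$, such that
\[
\|W_{k,N}\|_{Y_r}+\|W_{k,N}\|_{L^2}+\|\partial_tW_{k,N}\|_{L^2}\le D .
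\]
It follows that, uniformly in $t$,
\begin{equation}\label{e:weak}
\|W_{k,N}\|_{H^{-1}}+\|\cR(\partial_t+A)W_{k,N}\|_{\Hs}\to0\qquad\text{as }N\to\infty .
\end{equation}

\emph{Step 3: superposition.} For distinct dyadic numbers $N_{k,j}\ge n^2$, set
\[
w:=J^{-1/2}\sum_{k\in\cK}\sum_{j=1}^JW_{k,N_{k,j}} .
\]
Then $\|w\|_{Y_r}\lesssim DJ^{1/r-1/2}$. Since $r>2$, we can fix $J$ so that $\|w\|_{Y_r}\le\delta'$.

Now choose the $N_{k,j}$ one after another, each sufficiently large. By \eqref{e:Pi} and \eqref{e:weak}, we can make the following quantities at most $\delta'$, uniformly in $t$: the norm $\|\cR(\partial_t+A)w\|_{\Hs}$, the quantity $\Pi(u,w)$, and the sum of $\Pi(W,W')$ over all pairs of distinct packets in $w$. The diagonal terms are controlled by \eqref{e:packet} and \eqref{e:amp}. We obtain
\[
\|\theta^2R+w\otimes w\|_{\Hs}\lesssim\delta',\qquad\Pi(w,w)\lesssim\sum_k\|a_k^2\|_{\Hs}+\delta'\lesssim\|R\|_{\Hs}+\delta' .
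\]
The proposition follows by taking $\delta'$ to be a small multiple of $\delta$. \qed

\end{document}
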